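\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fd}{\mathfrak d}
\newcommand{\en}{\mathfrak e}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Covers of Symplectic 4-Manifolds]{Minimality and Embedded Surfaces in Covers of Symplectic 4-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Taubes' constraints on embedded surfaces from closed symplectic 4-manifolds to all of their infinite regular covers. If $X$ is not rational or ruled, then surfaces of positive genus and non-negative square in such a cover satisfy the adjunction inequality, spheres of non-negative square are null-homologous, and smooth $-1$-spheres are homologous up to sign to lifts of exceptional spheres. It follows that every smooth $-1$-sphere in $X$ is homotopic to an exceptional sphere, and that the homotopy type of the minimal model is a smooth invariant. No assumption is made on the fundamental group.
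\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The Kodaira dimension of a symplectic 4-manifold is read off from its minimal model, so each construction of such manifolds raises the question of which exceptional spheres it creates. For fiber sums this was settled by Usher \cite{U} in positive genus and by Dorfmeister \cite{D} in genus zero. Their criteria concern symplectic spheres. They carry smooth information because of a theorem of Taubes \cite{T3} and T.-J. Li \cite{Li}: unless the manifold is rational or ruled, every smoothly embedded $-1$-sphere is homologous, up to sign, to an exceptional sphere. In the same manifolds, spheres of non-negative square are homologically inessential \cite{FS,Li}, and surfaces of higher genus obey the adjunction inequality \cite{KM1,MST,OS}.

All of these results are about homology classes. Fiber sums, however, realize every finitely presented group \cite{G}, and when $\pi_1$ is large, $H_2$ retains little of $\pi_2$. This matters for minimal models, since the homotopy type of a blow-down is governed by the homotopy class of the sphere that is collapsed. Finite covers recover some of the missing information, as in \cite{KMT} and \cite{FV}, but a class in $\pi_2$ need not survive in the homology of any of them. In this paper we prove the constraints in every infinite regular cover, and in particular in the universal cover.

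The tool is Seiberg-Witten theory on the cover itself. The equations have been studied on manifolds with asymptotically flat symplectic ends by Kronheimer and Mrowka \cite{KM2}, and with exact symplectic ends of bounded geometry by B. Zhang \cite{Z}. Section \ref{pre} adapts their estimates, which go back to Taubes \cite{T1}. In both works the solutions decay uniformly at infinity. On a cover this fails: the symplectic form need not be exact at infinity, and closed holomorphic curves can slide off to infinity.

Section \ref{reg} deals with this difficulty. We perturb the equations periodically, in a way that depends on the value of the spinor. After this perturbation, only countably many objects can escape to infinity, so none of them can do so along a continuous path. The moduli space may remain non-compact, but the component that contains Taubes' solution is compact, and this suffices.

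The applications are derived case by case in Section \ref{min}. Those concerning spheres rest on the following extension of Taubes' theorem in \cite{T2}. Let $\fs_0$ be the canonical spin$^c$ structure of a cover $M$. A compactly supported diffeomorphism $\varphi$ of $M$ changes $\fs_0$ by a class $e(\varphi)\in H^2_c(M;\Z)=H_2(M;\Z)$.

\begin{lemma}\label{key}
Let $M$ be an infinite regular cover of a closed symplectic 4-manifold $(X,\omega)$, and let $\varphi$ be a compactly supported diffeomorphism of $M$. Then either $e(\varphi)=0$ or $\omega\cdot e(\varphi)>0$.
\end{lemma}

Together with a neck-stretching argument, this leads to our main result.

\begin{theorem}\label{main}
Let $(X,\omega)$ be a closed symplectic 4-manifold which is not rational or ruled, with canonical class $K$, and let $M$ be an infinite regular cover of $X$. Let $\Sigma\subset M$ be a smoothly embedded, closed, connected, oriented surface of genus $g$.
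\begin{enumerate}
\item If $g=0$ and $\Sigma^2=-1$, then one of $\pm[\Sigma]\in H_2(M;\Z)$ is the class of a lift of an exceptional sphere of $X$.
\item If $g=0$ and $\Sigma^2\ge0$, then $[\Sigma]=0$ in $H_2(M;\Z)$.
\item If $g\ge1$ and $\Sigma^2\ge0$, then $2g-2\ge\Sigma^2+|K\cdot\Sigma|$.
\end{enumerate}
\end{theorem}

By (2), (3) and the adjunction formula, the generalized Thom conjecture holds in $M$: a closed connected symplectic surface of non-negative square minimizes genus among connected surfaces in its class in $H_2(M;\Z)$. For $X$ itself we obtain the following.

\begin{cor}\label{closed}
Let $X$ be a closed symplectic 4-manifold with universal cover $\widetilde X$.
\begin{enumerate}
\item $X$ is minimal if and only if $\widetilde X$ contains no smoothly embedded $-1$-sphere. It is rational or ruled if and only if $\widetilde X$ contains a homotopically essential embedded sphere of non-negative square.
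\item If $X$ is not rational or ruled, every smoothly embedded $-1$-sphere in $X$, suitably oriented, is homotopic to an exceptional sphere. Every smoothly embedded sphere of non-negative square is null-homotopic.
\item If $X$ is not rational or ruled and is diffeomorphic, as an oriented manifold, to $Y\#n\overline{\mathbb CP^2}$, then $Y$ is homotopy equivalent to a symplectic blow-down of $X$. The homotopy type of the minimal model depends only on the oriented diffeomorphism type of $X$.
\end{enumerate}
\end{cor}

In particular, every minimal fiber sum in \cite{U} and \cite{D} has a smoothly minimal universal cover.

\section{Preliminaries\label{pre}}

This section fixes notation and sets up the Seiberg-Witten equations on a cover. The cover does not have to be regular here.

\subsection{Notation}

Throughout, $(X,\omega)$ is a closed connected symplectic 4-manifold with canonical class $K$, and $M\to X$ is a connected cover of infinite degree. Objects on $X$ are pulled back to $M$ without change of notation. We identify $H_2(M;\Z)$ with $H^2_c(M;\Z)$ and put
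\[
d(e)=e^2-K\cdot e,\qquad e\in H_2(M;\Z).
\]
This number is even. We write $r$ for the distance from a base point of $M$, and $B_R=\{r<R\}$.

\subsection{Minimality of 4-Manifolds}

An exceptional sphere is an embedded symplectic sphere of square $-1$, and $X$ is minimal if it has none. Blowing down a maximal disjoint collection $E_1,\dots,E_k$ of exceptional spheres gives a minimal model $(X_0,\omega_0)$. Its canonical class $K_0$ satisfies $K=K_0+\sum E_i$.

\begin{lemma}\label{inflate}
Suppose $X$ is not rational or ruled. For every $t\ge0$ and every sufficiently small $\lambda>0$, the class
\[
\omega_{t,\lambda}=[\omega_0]+tK_0-\lambda\textstyle\sum E_i
\]
is represented by a symplectic form on $X$ with real canonical class $K$.
\end{lemma}

\begin{proof}
It is enough to realize $[\omega_0]+tK_0$ on $X_0$ and then make small blow-ups.

If $b^+>1$, then $K_0$ is dual to an embedded symplectic surface, possibly empty or disconnected \cite[Thm. 0.2]{T3}. A component of genus $g$ has square $g-1$, which is non-negative by minimality. Inflation along the components \cite{M} gives the required form.

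If $b^+=1$, then $K_0^2\ge0$ and $K_0\cdot\omega_0\ge0$ by \cite{Liu}. So the class lies in the component of the positive cone containing $[\omega_0]$. On a minimal manifold, every class in this component is represented by a symplectic form with canonical class $K_0$ \cite{LL}.
\end{proof}

\subsection{The Seiberg-Witten Equations on a Cover}

\subsubsection{Monopoles}

We use the conventions of \cite{KM3}. Let $\fu$ be the bundle of traceless Hermitian endomorphisms of $S^+$, with the Hilbert-Schmidt norm. Clifford multiplication $\rho$ identifies it with $i\Lambda^+$, and $|\rho(\theta)|=2|\theta|$ for self-dual $\theta$. Put $q(\Phi)=(\Phi\Phi^*)_0\in\fu$. With $s$ the scalar curvature, the Weitzenb\"ock formula is
\begin{equation}\label{weitz}
D_A^*D_A=\nabla_A^*\nabla_A+\tfrac s4+\tfrac12\rho(F^+_{A^t}).
\end{equation}

Fix a compatible almost complex structure on $X$, with metric $\mathbf g_0$. The canonical spin$^c$ structure $\fs_0$ has a unit spinor $\Phi_0$ with $\rho(\omega)\Phi_0=-2i\Phi_0$, and a connection $A_0$ with $D_{A_0}\Phi_0=0$. Put $q_0=q(\Phi_0)$. We multiply $\omega$ by a large constant, so that the injectivity radius exceeds $10$ and the curvature of $\mathbf g_0$, the form $F_{A_0^t}$ and $\nabla_{A_0}\Phi_0$ are bounded by a small universal constant $\varepsilon$.

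Let $p:\fu\to\fu$ be a smooth fiber-preserving map over $X$ such that
\begin{equation}\label{pcond}
|p|\le\tfrac1{16},\qquad \operatorname{supp}p\subset\{y:\tfrac14\le|y-q_0|\le\tfrac12\}.
\end{equation}
It will be chosen in Section \ref{reg}. The \emph{periodic datum} is $\fd_0=(\mathbf g_0,P_0)$, where $P_0(y)=\frac12\rho(F^+_{A_0^t})-q_0+p(y)$. A \emph{datum} is a pair $\fd=(\mathbf g,P)$ which agrees with $\fd_0$ outside a compact set $Z\subset M$. Here $\mathbf g$ is a metric and $P:\fu\to\fu$ is a bounded smooth fiber-preserving map over $M$. Spinor bundles for different metrics are identified in the usual way.

For a Hermitian line bundle $L$ and a connection and spinor $(A,\Phi)$ on $\fs_0\otimes L$, the equations are
\begin{equation}\label{sw}
D_A\Phi=0,\qquad \tfrac12\rho(F^+_{A^t})=q(\Phi)+P(q(\Phi)).
\end{equation}
Outside $Z$, write $A=A_0\otimes a$ and $\Phi=\alpha\Phi_0+\beta$, where $\alpha$ is a section of $L$ and $\beta\perp\Phi_0$. Put
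\[
F=F_a,\qquad \xi=\nabla_a\alpha,\qquad Q=q(\Phi)-q_0,\qquad \en=|\xi|^2+|\nabla_A\beta|^2+|Q|^2.
\]
The second equation becomes $\rho(F^+)=Q+p(q(\Phi))$, and
\begin{equation}\label{Q}
|Q|^2=\tfrac12(1-|\alpha|^2)^2+|\beta|^2+|\alpha|^2|\beta|^2+\tfrac12|\beta|^4.
\end{equation}

A \emph{monopole} is a smooth solution of \eqref{sw} for which $\Phi$ is bounded and $|F|^2$ and $\en$ are integrable on $M\setminus Z$. Monopoles are considered up to isomorphism of $L$. Those for $\fd_0$ are called \emph{periodic}; this refers to the equations and not to the solution. The periodic monopole $(A_0,\Phi_0)$ is the \emph{vacuum}. A \emph{vortex} is a point of $M\setminus Z$ at which $|\alpha|<\frac12$. By \eqref{Q}, we have $|Q|>\frac12$ at a vortex.

\subsubsection{Energy}

Fix a smooth function $h$ on $[0,\infty)$ with $h(x)=1/x$ for $x\ge\frac14$. On $M\setminus Z$ put
\[
j=h(|\alpha|^2)\im(\bar\alpha\xi),\qquad \Theta=iF+dj.
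\]
Then $|j|\le C|\xi|$. Since $d\im(\xi/\alpha)=-iF$ wherever $\alpha\ne0$, the closed form $\Theta$ vanishes except at vortices. The next lemma is a pointwise form of the energy identity of \cite{T1,KM2}.

\begin{lemma}\label{energy}
There is a universal constant $C_0$ such that, for every solution on $M\setminus Z$, there is a 3-form $V$ with
\[
\tfrac12\en\,\vol\le\Theta\wedge\omega+dV,\qquad |V|\le C_0\,\en.
\]
\end{lemma}

\begin{proof}
Write $\equiv$ for equality modulo terms of size $O(\varepsilon\en)$ and divergences of vector fields of size $O(\en)$. Note that $|\beta|^2\le\en$. For a 2-form $\theta$, put $\ell(\theta)=\langle\rho(\theta)\Phi_0,\Phi_0\rangle=-i*(\theta\wedge\omega)$.

We have $D_A\Phi=\rho(\xi)\Phi_0+D_A\beta$. The three terms of $|D_A\Phi|^2$ are
\begin{align*}
|\rho(\xi)\Phi_0|^2&=|\xi|^2-\ell(\bar\xi\wedge\xi),\\
|D_A\beta|^2&\equiv|\nabla_A\beta|^2+\langle\rho(F^+)\beta,\beta\rangle,\\
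2\re\langle\rho(\xi)\Phi_0,D_A\beta\rangle&\equiv2\re\langle\rho(F^+)\alpha\Phi_0,\beta\rangle.
\end{align*}
The second line is \eqref{weitz}. The third follows by integrating by parts, since $\beta\perp\Phi_0$ and
\[
D_A(\rho(\xi)\Phi_0)=\rho(F^+)\alpha\Phi_0+(d_a^*\xi)\Phi_0-2\nabla_\xi\Phi_0.
\]
Now add the three lines, using $\langle\rho(F^+)\Phi,\Phi\rangle=\langle\rho(F^+),Q\rangle+\ell(F)$ and $d(\bar\alpha\xi)=\bar\xi\wedge\xi+|\alpha|^2F$. This gives
\[
0\equiv|\xi|^2+|\nabla_A\beta|^2+\langle Q+p,Q\rangle-*\big((iF+d\im(\bar\alpha\xi))\wedge\omega\big).
\]
By \eqref{pcond}, $|p|\le\frac14|Q|$. Moreover $|\im(\bar\alpha\xi)-j|\le C\big|1-|\alpha|^2\big||\xi|\le C\en$. As $\omega$ is closed, the last term may therefore be replaced by $*(\Theta\wedge\omega)$. The lemma follows when $\varepsilon$ is small.
\end{proof}

\subsubsection{Vortices and Decay}

We will often use the standard interior estimate for \eqref{sw}. On a ball where $\Phi$ is bounded and the curvature is bounded in $L^2$, the Coulomb gauge and elliptic bootstrapping bound all derivatives on a smaller ball. A sequence of solutions with such bounds has a subsequence which converges smoothly on compact sets, up to isomorphism.

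\begin{lemma}\label{decay}
Let a solution on $M\setminus Z$ have $\sup|\Phi|$, $\|F\|_{L^2}$ and $\int\en$ at most $\Lambda$. Let $Z'$ be the $2$-neighborhood of $Z$.
\begin{enumerate}
\item The vortices outside $Z'$ lie in at most $N(\Lambda)$ balls of radius $2$.
\item Suppose $Z'\subset B_R$ and there are no vortices outside $B_R$. Trivialize $L$ there so that $\alpha>0$, and put $v=(a,\Phi-\Phi_0)$. Then outside $B_{R+1}$,
\[
|\nabla^mv|\le C(m,\Lambda,R)\,e^{-\delta r/4},\qquad \delta=1/(4C_0).
\]
The function $e^{-\delta r/4}$ is square integrable on $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The interior estimate bounds $\xi$. By \eqref{Q}, the unit ball about a vortex therefore carries a definite amount of $\int\en$. A maximal disjoint family of such balls gives (1).

For (2), take $R'>R$ and let $W=\max(e^{\delta\min(r,R')}-e^{\delta R},0)$. The form $\Theta$ vanishes on the support of $W$, and $V$ is integrable. Lemma \ref{energy} gives
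\[
\tfrac12\int W\en\le C_0\int|dW|\,\en\le\tfrac14\int W\en+\tfrac14e^{\delta R}\Lambda.
\]
Letting $R'\to\infty$ bounds $\int e^{\delta r}\en$. In the given trivialization $|v|^2\le C\en$, so the $L^2$ norm of $v$ on a unit ball is at most $Ce^{-\delta r/2}$. All derivatives of $v$ are bounded by the interior estimate, and interpolation gives the stated decay. Finally, volume comparison gives $\vol(B_R)\le Ce^{3\sqrt\varepsilon R}$, and we may assume $3\sqrt\varepsilon<\delta/2$.
\end{proof}

Thus $\alpha$ trivializes $L$ outside a compact set for every monopole. The relative Chern class $e\in H^2_c(M;\Z)$ of this trivialization is the \emph{class} of the monopole. For a periodic monopole, $\Theta$ is defined on all of $M$ and represents $2\pi e$. Hence
\begin{equation}\label{area}
\tfrac12\int_M\en\le\int_M\Theta\wedge\omega=2\pi\,\omega\cdot e.
\end{equation}
If $\en=0$, then $\beta=0$ and $\alpha$ is a parallel unit section. So \emph{a periodic monopole which has no vortices, or which has $\omega\cdot e\le0$, is the vacuum.}

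\subsubsection{Moduli Spaces}

Fix a line bundle, trivialized near infinity, with relative Chern class $e$. Consider pairs $(A,\Phi)$ of class $L^2_4$ which differ from $(A_0,\Phi_0)$ by an $L^2_4$ term near infinity, modulo gauge transformations in $1+L^2_5$. Since $|\Phi|\to1$ at infinity, $\Delta+|\Phi|^2$ is invertible. So the action is free and has the usual slices, and the quotient is a second countable Hilbert manifold, as in \cite[Section 3]{KM2}. By Lemma \ref{decay} and elliptic regularity, the solutions in this quotient are exactly the monopoles of class $e$.

With primes denoting derivatives, the gauge-fixed linearization is
\[
\mathcal D(b,\psi)=\big(D_A\psi+\rho(b)\Phi,\ \ \rho(d^+b)-(1+P')q'(\psi),\ \ d^*b-i\im\langle\psi,\Phi\rangle\big).
\]

\begin{lemma}\label{index}
The operator $\mathcal D$ is invertible at the vacuum. At a monopole of class $e$ it is Fredholm of index $d(e)$.
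\end{lemma}

\begin{proof}
At the vacuum $P'=0$. Give the squared norm of the middle component the weight $\frac12$. On flat $\mathbb C^2$, the cross terms cancel on expanding and integrating by parts, and $\|\mathcal Dv\|^2=\|\nabla v\|^2+\|v\|^2$. Thus $\mathcal D^*\mathcal D=\nabla^*\nabla+1$. The system is square with constant coefficients, so the same formula holds for $\mathcal D\mathcal D^*$.

On $M$, the same algebraic identities show that both products equal $\nabla^*\nabla+1$, up to zeroth order terms involving curvature and $\nabla\Phi_0$. These terms are $O(\varepsilon)$, so $\mathcal D$ is invertible.

At any monopole, $\mathcal D$ differs from the vacuum operator near infinity by decaying zeroth order terms. It is therefore Fredholm. By excision \cite{GL}, its index exceeds that of the vacuum operator by the change in the real index of the Dirac operator on twisting by $e$. This change is $e^2-K\cdot e$.
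\end{proof}

An element of the cokernel of $\mathcal D$ has vanishing third component. We write it as $(\zeta,w)$, where $\zeta$ is a negative spinor and $w$ is a section of $\fu$.

\begin{lemma}\label{coker}
If $w$ vanishes on a non-empty open set, then $(\zeta,w)=0$.
\end{lemma}

\begin{proof}
On that set, $\re\langle\rho(b)\Phi,\zeta\rangle=0$ for all $b$. Hence $\zeta=0$ there wherever $\Phi\ne0$. By unique continuation, $\Phi$ vanishes on no open set. So $(\zeta,w)$ vanishes on an open set. Since $\mathcal D\mathcal D^*$ has scalar principal symbol, Aronszajn's theorem \cite{A} finishes the proof.
\end{proof}

Perturbations are taken from separable Banach spaces of smooth maps, dense in the relevant $C^\infty$ spaces. By Lemma \ref{coker} and the Sard-Smale theorem, adding to $P$ a generic section of $\fu$ supported in a given ball makes all moduli spaces regular. The same holds for the parametrized moduli spaces over the interior of a path of data, with the endpoints fixed.

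Call a datum \emph{non-negative} if all of its monopoles have $d(e)\ge0$. Generic data are non-negative. So are the interior points of a generic path, because $d(e)+1\ge0$ there and $d(e)$ is even.

\subsubsection{Monopoles of Class Zero}

Let $B$ be a spin$^c$ connection on $\fs_0$ for the metric $\mathbf g$, equal to $A_0$ outside $Z$. A monopole of class $0$ can be written as $A=B+b$, with $\alpha>0$ near infinity. Put $f=i\,db$. Fix a cutoff function $\chi$ which vanishes near $Z$ and equals $1$ outside a compact set.

\begin{lemma}\label{zero}
Let $\sigma$ be a closed 2-form equal to $\omega$ outside $Z$. Every monopole of class $0$ satisfies $|\Phi|\le C$ and
\begin{equation}\label{est}
\tfrac12\int\chi\en\le C-\int(1-\chi)f\wedge\sigma,\qquad
\|f\|^2_{L^2}\le C\vol\{\chi\ne1\}+C\int\chi\en.
\end{equation}
The constant $C$ depends only on $\chi$ and on upper bounds for $|P|$, $|s|$ and $|F_{B^t}|$.
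\end{lemma}

\begin{proof}
By \eqref{weitz} and \eqref{sw},
\begin{equation}\label{max}
\tfrac12\Delta|\Phi|^2+|\nabla_A\Phi|^2+\tfrac12|\Phi|^4+\big\langle(\tfrac s4+P)\Phi,\Phi\big\rangle=0.
\end{equation}
Since $|\Phi|\to1$ at infinity, the maximum principle bounds $\Phi$, and hence $f^+$. Integrating \eqref{max} against a cutoff bounds $\int\en$ over the support of $d\chi$.

The form $ib+\chi j$ has compact support, and its differential is $\chi\Theta+(1-\chi)f+d\chi\wedge j$. The wedge product of this differential with $\sigma$ has integral zero. Multiplying the inequality of Lemma \ref{energy} by $\chi$ and integrating now gives the first estimate.

Since $b$ decays, $\int f\wedge f=0$, so $\|f\|^2=2\|f^+\|^2$. Where $\chi=1$ we have $|f^+|^2\le C\en$. This gives the second estimate.
\end{proof}

Take a smooth path of data $\fd_t$, $t\in[0,1]$, with a common $Z$, and take $\sigma=\omega$. Then \eqref{est} gives $\|f\|^2\le C+C\|f\|$. After enlarging $Z$, all monopoles of class $0$ along the path therefore satisfy the hypotheses of Lemma \ref{decay} with the same $\Lambda$.

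\begin{cor}\label{compact}
Along such a path, a closed set of monopoles of class $0$ with no vortices outside a fixed ball is compact.
\end{cor}

\begin{proof}
A sequence in this set has a subsequence converging on compact sets, up to isomorphism, to a monopole. On a shell outside the ball the sections $\alpha/|\alpha|$ converge. So the isomorphisms can be adjusted to match the trivializations $\alpha>0$ there, and the limit has class $0$. The uniform decay in Lemma \ref{decay} then gives convergence in $L^2_4$.
\end{proof}

\section{Monopoles on Regular Covers\label{reg}}

From now on $M\to X$ is regular, with infinite deck group $G$. The hypothesis on vortices in Corollary \ref{compact} is a real restriction.

\begin{example}
Let $X$ be a flat product $T^2\times T^2$, let $M=T^2\times\mathbb C$, and take $p=0$. The one-vortex solution on $\mathbb C$, centered at any point $z$, pulls back to a periodic monopole of class $e=[T^2]$, with $d(e)=0$. These monopoles form a continuous family which leaves every compact set. For a non-periodic datum, a monopole of class $0$ can thus be expected to split into a piece of class $-e$ near $Z$ and a torus that drifts away.
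\end{example}

We choose $p$ so that no such families exist. The argument is modeled on transversality for somewhere injective holomorphic curves \cite{MS}, with $q(\Phi)$ in the role of the curve.

\begin{lemma}\label{uc}
Two periodic monopoles for which $q(\Phi)=q(\Phi')$ on a non-empty open set are isomorphic.
\end{lemma}

\begin{proof}
The zero set of $\Phi$ has Hausdorff dimension at most $2$ \cite{B}. Its complement $M^*$ is therefore dense, and meets each connected open set in a connected set. Let $U\subset M^*$ be the interior of the set where $q(\Phi)=q(\Phi')$, and let $x\in M^*$ lie in the closure of $U$.

Near $x$, identify the two line bundles so that $\langle\Phi',\Phi\rangle>0$. Write $\Phi'=\Phi+\psi$ and $A'=A+b$. Then $\psi=0$ on $U$. The Dirac equations give $\rho(b)\Phi'=-D_A\psi$, so $|b|\le C|\nabla\psi|$. Subtracting the two Weitzenb\"ock formulas gives
\[
\nabla_A^*\nabla_A\psi=-(d^*b)\Phi'+O(|\psi|+|\nabla\psi|).
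\]
Applying $\Delta$ to $\im\langle\psi,\Phi\rangle=0$ shows that $\im\langle\nabla_A^*\nabla_A\psi,\Phi\rangle=O(|\psi|+|\nabla\psi|)$. The same bound thus holds for $d^*b$, and so for $\nabla_A^*\nabla_A\psi$. By \cite{A}, $\psi=0$ near $x$.

Hence $U=M^*$, and the monopoles are isomorphic over $M^*$. The isomorphism is a parallel section of $L'\otimes L^{-1}$, which is flat on all of $M$ by density. Since $M^*$ meets each ball in a connected set, the section extends to $M$.
\end{proof}

\begin{lemma}\label{countable}
For generic $p$ satisfying \eqref{pcond}, the datum $\fd_0$ is non-negative, and only countably many periodic monopoles on $M$ have $d(e)=0$.
\end{lemma}

\begin{proof}
Let $u$ be a periodic monopole other than the vacuum, and let $H\subset G$ consist of those $\gamma$ with $\gamma^*u\cong u$. This group preserves the non-empty compact set $\{|Q|\ge\frac14\}$, so it is finite. Each isomorphism $\gamma^*u\cong u$ is unique, so $H$ acts on $L$. Thus $u$ descends to a periodic monopole $\bar u$ on $M/H$, whose class $\bar e$ satisfies $d(e)=|H|\,d(\bar e)$.

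We claim that at $\bar u$ the linearization becomes surjective when $p$ is also allowed to vary. Otherwise there is a non-zero cokernel element $(\zeta,w)$ such that
\begin{equation}\label{orth}
\int_{M/H}\langle w,\dot p(q(\Phi))\rangle=0
\end{equation}
for all variations $\dot p$. The open set $U=\{\frac14<|Q|<\frac12\}\subset M/H$ is non-empty, because $\bar u$ has a vortex and $Q$ tends to zero at infinity.

Regard $q(\Phi)$ as a map from $M/H$ to the total space of $\fu$ over $X$. By Lemma \ref{uc}, for $\gamma\notin H$ the set where $\gamma^*q(\Phi)=q(\Phi)$ is nowhere dense in $M$. By Baire's theorem, there is a dense set of points $x\in U$ at which $q(\Phi)$ takes a value that it takes nowhere else. The set $\{|Q|\ge\frac14\}$ is compact. So if $\dot p$ is supported close enough to this value, $\dot p(q(\Phi))$ is supported in a small neighborhood of $x$. Then \eqref{orth} forces $w(x)=0$. Hence $w=0$ on $U$, which contradicts Lemma \ref{coker}.

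For each finite subgroup $H$ and each class $\bar e$, apply the Sard-Smale theorem to the open part of the universal moduli space on $M/H$ where this surjectivity holds. There are countably many pairs $(H,\bar e)$. So for generic $p$, every $\bar u$ obtained as above is regular. Then $d(\bar e)\ge0$. Those with $d(\bar e)=0$ are isolated points of a second countable space, so there are countably many of them.
\end{proof}

Fix such a $p$. The next theorem takes the place of Taubes' non-vanishing theorem.

\begin{theorem}\label{exist}
Every non-negative datum on $M$ admits a monopole of class $0$.
\end{theorem}

\begin{proof}
Suppose that $\fd_1$ is non-negative and admits none. Join $\fd_0$ to $\fd_1$ by a generic path $\fd_t$, so that every $\fd_t$ is non-negative. Let $\mathcal M$ be the space of pairs $(t,u)$, where $u$ is a monopole of class $0$ for $\fd_t$. By \eqref{area} and Lemma \ref{index}, $\mathcal M$ is a 1-manifold whose only boundary point is the vacuum at $t=0$. We show that the component $\mathcal M_0$ of this point is compact, which is impossible.

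Fix a compact set $M_0\subset M$ whose translates cover $M$. For $\gamma\in G$ with $\gamma M_0$ disjoint from $Z$, define a continuous function on $\mathcal M$ by
\[
y_\gamma(u)=\max_{\gamma M_0}|Q|.
\]
By Lemma \ref{countable}, there is a number $c\in(0,\frac12)$ such that no periodic monopole with $d(e)=0$ has $\max_{M_0}|Q|=c$.

\medskip
{\bf Only finitely many $y_\gamma$ take the value $c$.} Otherwise there are $\gamma_n\to\infty$ in $G$ and $(t_n,u_n)\in\mathcal M$ with $y_{\gamma_n}(u_n)=c$. By Lemmas \ref{zero} and \ref{decay}, the vortices of $u_n$ away from $Z$ lie in a bounded number of balls of radius $2$. Pass to a subsequence and group together the balls which remain a bounded distance apart. We obtain a radius $R$ and sequences
\[
\gamma_n^0=1,\quad \gamma_n^1=\gamma_n,\quad \gamma_n^2,\ \dots,\ \gamma_n^m
\]
in $G$ with the following properties. The distances between the balls $\gamma_n^iB_R$ tend to infinity, $B_R$ contains $Z$, and these balls contain all vortices of $u_n$.

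After passing to a further subsequence, $t_n\to t$, and $(\gamma_n^i)^*u_n$ converges on compact sets, up to isomorphism, to a solution $u^i$. The uniform bounds and Fatou's lemma show that $u^i$ is a monopole. It is a monopole for $\fd_t$ if $i=0$, and is periodic if $i\ge1$. Let $e^i$ be its class.

Outside the balls we have $|\alpha|\ge\frac12$. So the class of $u_n$ is the sum of the relative Chern classes of $(L,\alpha)$ on the individual balls, and for large $n$ these agree with those of the limits. Thus $\sum_i\gamma_n^ie^i=0$. The summands have disjoint supports, and $d$ is $G$-invariant, so
\[
\sum_i d(e^i)=0.
\]
Each term is non-negative, hence $d(e^1)=0$. But $u^1$ is periodic and has $\max_{M_0}|Q|=c$. This contradicts the choice of $c$.

\medskip
{\bf Compactness of $\mathcal M_0$.} Every $y_\gamma$ vanishes at the vacuum. By connectedness, $y_\gamma<c$ on all of $\mathcal M_0$, for all but finitely many $\gamma$. Since $|Q|>\frac12$ at a vortex, the monopoles in $\mathcal M_0$ have no vortices outside a fixed ball. By Corollary \ref{compact}, $\mathcal M_0$ is compact.
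\end{proof}

\section{Minimality of Covers\label{min}}

We first prove Lemma \ref{key}, and then treat the three cases of Theorem \ref{main} in turn.

\subsection{Compactly Supported Diffeomorphisms}

\begin{proof}[Proof of Lemma \ref{key}]
The push-forward $\varphi_*\fd_0$ is a datum. Pulling back by $\varphi$ identifies its monopoles with the periodic ones and preserves the index of $\mathcal D$. So $\varphi_*\fd_0$ is non-negative, and by Theorem \ref{exist} it admits a monopole of class $0$. The pull-back of this monopole is a periodic monopole of class $e(\varphi)$. If $\omega\cdot e(\varphi)\le0$, it is the vacuum by \eqref{area}, and $e(\varphi)=0$.
\end{proof}

\subsection{Spheres of Square $-1$}

As in the closed case \cite{T3,Li}, we use reflections. A smoothly embedded $-1$-sphere $S\subset M$ determines a diffeomorphism which is supported in a tubular neighborhood of $S$ and sends $[S]$ to $-[S]$. It is induced by complex conjugation on $\overline{\mathbb CP^2}$. It changes the spin$^c$ structure of class $e$ by a multiple of $S$, and reverses the sign of $c_1\cdot S=2e\cdot S-K\cdot S$. It therefore acts by
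\[
r_S(e)=e+(2e\cdot S-K\cdot S)\,S.
\]

Let $\mathcal O$ be the orbit of $0$ under the group generated by all the $r_S$. This set depends on the symplectic form only through $K$. Suppose that $X$ is not rational or ruled. Then Lemma \ref{key} applies to each form of Lemma \ref{inflate}, so
\begin{equation}\label{pos}
\omega_{t,\lambda}\cdot e>0\quad\text{for all non-zero }e\in\mathcal O.
\end{equation}
Letting $\lambda\to0$, and then taking $t=0$ or $t\to\infty$, we obtain
\begin{equation}\label{nef}
\omega_0\cdot e\ge0\quad\text{and}\quad K_0\cdot e\ge0\quad\text{for all }e\in\mathcal O.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $\widetilde E_j$ be the lifts of $E_1,\dots,E_k$. They are disjoint $-1$-spheres with $K\cdot\widetilde E_j=-1$ and $\omega_0\cdot\widetilde E_j=K_0\cdot\widetilde E_j=0$. The number $K\cdot\Sigma$ is odd, so we may orient $\Sigma$ so that $m=-K\cdot\Sigma\ge1$.

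Since $r_\Sigma(0)=m\Sigma$ lies in $\mathcal O$, \eqref{nef} gives $\omega_0\cdot\Sigma\ge0$ and $K_0\cdot\Sigma\ge0$. Put $a_j=\Sigma\cdot\widetilde E_j$; all but finitely many of these vanish. Then
\[
\textstyle\sum_j a_j=-m-K_0\cdot\Sigma\le-m.
\]
Let $J=\{j:a_j<0\}$ and $n=\sum_{j\in J}|a_j|$, so that $n\ge m$ and $n\ge|J|$. Reflect $0$ in each $\widetilde E_j$ with $j\in J$, and then in $\Sigma$. The result is
\[
e=\sum_{j\in J}\widetilde E_j-(2n-m)\Sigma\ \in\ \mathcal O.
\]
As $2n-m>0$, applying \eqref{nef} to $e$ forces $\omega_0\cdot\Sigma=K_0\cdot\Sigma=0$. Hence $\sum a_j=-m$ and $\omega_{0,\lambda}\cdot\Sigma=\lambda m$. It follows that
\[
\omega_{0,\lambda}\cdot e=\lambda\big(|J|-m(2n-m)\big).
\]
This is non-positive, because $|J|\le n\le2n-m\le m(2n-m)$. By \eqref{pos}, $e=0$, and all of these inequalities are equalities. So $m=n=|J|=1$, and the equation $e=0$ says that $[\Sigma]=[\widetilde E_j]$.
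\end{proof}

\subsection{Spheres of Non-negative Square}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $n=\Sigma^2\ge0$. Blow up $X$ at $n+1$ points off the image of $\Sigma$, and let $M'$ be the induced cover. Choose one lift $\widetilde E_i'$ of each new exceptional sphere, $0\le i\le n$. Tubing these to $\Sigma$ gives a $-1$-sphere in the class $\Sigma-\sum\widetilde E_i'$.

By the proof of part (1), this class is, up to sign, one of the mutually orthogonal lifts of the $E_i$ and the new exceptional spheres. It pairs to $1$ with each $\widetilde E_i'$. Hence $n=0$ and the class is $-\widetilde E_0'$. So $[\Sigma]=0$ in $H_2(M';\Z)$, which contains $H_2(M;\Z)$ as a direct summand.
\end{proof}

\subsection{Surfaces of Positive Genus}

We stretch a neck as in \cite{KM1}. The new point is that the energy on the infinite end is not bounded independently of the length of the neck.

\begin{lemma}\label{neck}
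Let $\Sigma\subset M$ have genus $g\ge1$, square $0$ and $k=K\cdot\Sigma>0$. Suppose that $\omega\cdot\Sigma>0$, or that $x\cdot\Sigma\ne0$ for some $x\in H_2(M;\Z)$. Then $k\le2g-2$.
\end{lemma}

\begin{proof}
Let $Y=S^1\times\Sigma$ bound a tubular neighborhood of $\Sigma$. Give $S^1$ length $1$. Give $\Sigma$ a metric of constant curvature and area $1$, with area form $\nu$. Its scalar curvature is $s=-4\pi(2g-2)$.

Choose a datum which has a product metric and $P=0$ near $Y$. Choose $B$ to be pulled back from $\Sigma$ near $Y$, with $iF_{B^t}=-2\pi k\nu$. Finally, choose a closed form $\sigma$ which equals $\omega$ outside a compact set and equals $c\nu$ near $Y$, with $c>0$. Under the second hypothesis, this is done by first adding to $\omega$ a multiple of a compactly supported form dual to $x$. Let $Z$ contain all of these modifications.

Insert a neck $N=[-T,T]\times Y$ with $T\ge1$. Make the datum non-negative by a small perturbation away from $N$. Theorem \ref{exist} gives a monopole of class $0$, and the constants in Lemma \ref{zero} do not depend on $T$.

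The set $\{\chi\ne1\}$ has volume $O(T)$, so \eqref{est} gives $\|f\|^2\le CT+C\sqrt T\,\|f\|$. Hence $\|f\|^2\le CT$. The left side of the first estimate in \eqref{est} is non-negative, and $\{\chi\ne1\}\setminus N$ has bounded volume. Therefore
\[
c\int_Nf\wedge\nu\le C+C\|f\|\le C\sqrt T.
\]

Choose two slices $Y_1$ and $Y_2$, one within distance $\sqrt T$ of each end of $N$, with $\int_{Y_i}|f|^2\le C\sqrt T$. Let $N'$ be the part of $N$ between them. By the Cauchy-Schwarz inequality on $N\setminus N'$,
\[
\int_{N'}f\wedge\nu\le CT^{3/4}.
\]
Hodge theory on $Y$ gives $|\int_Y\theta\wedge d\theta|\le C\|d\theta\|^2_{L^2(Y)}$ for every 1-form $\theta$. As $f$ is exact, Stokes' theorem gives $|\int_{N'}f\wedge f|\le C\sqrt T$. Put $\eta=\frac i2F_{A^t}=f-\pi k\nu$. Since $k>0$, the last two estimates give $\int_{N'}\eta\wedge\eta\ge-CT^{3/4}$, that is,
\begin{equation}\label{eta}
\int_{N'}|\eta|^2\le2\int_{N'}|\eta^+|^2+CT^{3/4}.
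\end{equation}

On each copy of $\Sigma$ we have $\int\eta=-\pi k$. So the left side of \eqref{eta} is at least $\pi^2k^2(2T-2\sqrt T)$. On $N$, the curvature equation gives $2|\eta^+|^2=\frac14|\Phi|^4$. Integrating \eqref{max} over $N$ against a cutoff gives
\[
\int_N|\Phi|^4\le-\frac s2\int_N|\Phi|^2+C,\qquad\text{so}\qquad \int_N|\Phi|^4\le\frac{s^2}4\,2T+C.
\]
The right side of \eqref{eta} is thus at most $\pi^2(2g-2)^2\,2T+CT^{3/4}$. Letting $T\to\infty$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Orient $\Sigma$ so that $K\cdot\Sigma\ge0$, and put $n=\Sigma^2$.

If $n>0$, blow up $X$ at $n$ points off the image of $\Sigma$. Tube $\Sigma$ to one lift of each new exceptional sphere. This gives a surface of genus $g$ and square $0$, on which the new canonical class takes the value $K\cdot\Sigma+n$. It has non-zero intersection with those lifts, so Lemma \ref{neck} applies.

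If $n=0$, we may assume that $K\cdot\Sigma>0$. If some compact class pairs non-trivially with $\Sigma$, Lemma \ref{neck} applies again. If none does, then $K_0\cdot\Sigma=K\cdot\Sigma>0$. So $\omega_{t,\lambda}\cdot\Sigma>0$ for large $t$, and we apply Lemma \ref{neck} to that symplectic form.
\end{proof}

\subsection{The Closed Manifold}

\begin{proof}[Proof of Corollary \ref{closed}]
Suppose first that $X$ is not rational or ruled. We check that parts (1) and (2) of Theorem \ref{main} hold for $\widetilde X$ even if $\pi_1(X)$ is finite.

If $X$ is simply connected, (1) is the theorem of Taubes and Li \cite{T3,Li}. If $\pi_1(X)$ is finite and non-trivial, then $1+b^+(\widetilde X)=|\pi_1(X)|\,(1+b^+(X))$, so $b^+(\widetilde X)>1$. Lemma \ref{key} for $\widetilde X$ then follows from \cite{T1,T2} and the diffeomorphism invariance of the Seiberg-Witten invariants, and our proof of (1) applies. In both cases (2) follows from (1) as above.

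Embedded spheres in $X$ lift to $\widetilde X$, and $H_2(\widetilde X;\Z)=\pi_2(X)$. This proves (2) of the corollary.

For (1), note that exceptional spheres lift to $\widetilde X$. A line or a fiber of a rational or ruled manifold lifts to an essential sphere of non-negative square. The minimal rational and ruled manifolds have universal cover $\mathbb CP^2$, $S^2\times S^2$ or $S^2\times\mathbb R^2$, and none of these contains a class of square $-1$. The remaining implications are the two statements just proved for $\widetilde X$.

For (3), the splitting gives $n$ disjoint $-1$-spheres in $X$. The manifold $Y$ is homeomorphic to the space obtained by collapsing each of them to a point. So it is homotopy equivalent to $X$ with a 3-cell attached along each sphere. Up to orientation, the attaching maps are homotopic to $n$ distinct spheres among the $E_i$. Hence $Y$ is homotopy equivalent to the blow-down of those spheres. If $Y$ is the minimal model for another symplectic form on $X$, then $n\le k$, and by symmetry $n=k$. So $Y\simeq X_0$.
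\end{proof}

Regularity of the cover was needed only in Section \ref{reg}, where it ensures that everything escaping to infinity lives on $M$ again.

\begin{question}
Does Theorem \ref{main} hold for irregular covers? Do symplectic surfaces of negative square minimize genus in infinite covers, as they do in closed manifolds \cite{OS}?
\end{question}

\begin{remark}
Corollary \ref{closed}(2) fails for general smooth manifolds with non-zero Seiberg-Witten invariants. Higman's group $\Gamma$ has no non-trivial finite quotients, and its presentation complex is acyclic and aspherical \cite{H,DV}. Let $W$ be a regular neighborhood of this complex in $\mathbb R^5$. Then $\partial W$ is a homology 4-sphere with fundamental group $\Gamma$.

The non-zero group $H^2(\Gamma;\Z\Gamma)=H_3(\widetilde W,\partial\widetilde W)$ is generated by lifts of the cocores of the 2-handles, and it injects into $\pi_2(\partial W)$. So the belt sphere of some 2-handle is essential, and it has square $0$. The manifold $K3\#\partial W$ contains this essential sphere, although it has non-zero Seiberg-Witten invariants \cite{KMT} and no non-trivial finite covers.
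\end{remark}

\begin{thebibliography}{KMT}

\bibitem[A]{A} Aronszajn, N. {\it A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order.} J. Math. Pures Appl. 36 (1957), 235--249.

\bibitem[B]{B} B\"ar, C. {\it On nodal sets for Dirac and Laplace operators.} Comm. Math. Phys. 188 (1997), 709--721.

\bibitem[D]{D} Dorfmeister, J. G. {\it Minimality of symplectic fiber sums along spheres.} arXiv:1005.0981.

\bibitem[DV]{DV} Dyer, E.; Vasquez, A. T. {\it Some small aspherical spaces.} J. Austral. Math. Soc. 16 (1973), 332--352.

\bibitem[FS]{FS} Fintushel, R.; Stern, R. J. {\it Immersed spheres in 4-manifolds and the immersed Thom conjecture.} Turkish J. Math. 19 (1995), 145--157.

\bibitem[FV]{FV} Friedl, S.; Vidussi, S. {\it Twisted Alexander polynomials detect fibered 3-manifolds.} Ann. of Math. (2) 173 (2011), 1587--1643.

\bibitem[G]{G} Gompf, R. E. {\it A new construction of symplectic manifolds.} Ann. of Math. (2) 142 (1995), 527--595.

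\bibitem[GL]{GL} Gromov, M.; Lawson, H. B. {\it Positive scalar curvature and the Dirac operator on complete Riemannian manifolds.} Publ. Math. IH\'ES 58 (1983), 83--196.

\bibitem[H]{H} Higman, G. {\it A finitely generated infinite simple group.} J. London Math. Soc. 26 (1951), 61--64.

\bibitem[KMT]{KMT} Kotschick, D.; Morgan, J. W.; Taubes, C. H. {\it Four-manifolds without symplectic structures but with nontrivial Seiberg-Witten invariants.} Math. Res. Lett. 2 (1995), 119--124.

\bibitem[KM1]{KM1} Kronheimer, P. B.; Mrowka, T. S. {\it The genus of embedded surfaces in the projective plane.} Math. Res. Lett. 1 (1994), 797--808.

\bibitem[KM2]{KM2} Kronheimer, P. B.; Mrowka, T. S. {\it Monopoles and contact structures.} Invent. Math. 130 (1997), 209--255.

\bibitem[KM3]{KM3} Kronheimer, P. B.; Mrowka, T. S. {\it Monopoles and three-manifolds.} Cambridge University Press, 2007.

\bibitem[Li]{Li} Li, T.-J. {\it Smoothly embedded spheres in symplectic 4-manifolds.} Proc. Amer. Math. Soc. 127 (1999), 609--613.

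\bibitem[LL]{LL} Li, T.-J.; Liu, A.-K. {\it Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$.} J. Differential Geom. 58 (2001), 331--370.

\bibitem[Liu]{Liu} Liu, A.-K. {\it Some new applications of general wall crossing formula, Gompf's conjecture and its applications.} Math. Res. Lett. 3 (1996), 569--585.

\bibitem[M]{M} McDuff, D. {\it From symplectic deformation to isotopy.} Topics in symplectic 4-manifolds, 85--99, Int. Press, 1998.

\bibitem[MS]{MS} McDuff, D.; Salamon, D. {\it $J$-holomorphic curves and symplectic topology.} Second edition. Amer. Math. Soc., 2012.

\bibitem[MST]{MST} Morgan, J. W.; Szab\'o, Z.; Taubes, C. H. {\it A product formula for the Seiberg-Witten invariants and the generalized Thom conjecture.} J. Differential Geom. 44 (1996), 706--788.

\bibitem[OS]{OS} Ozsv\'ath, P.; Szab\'o, Z. {\it The symplectic Thom conjecture.} Ann. of Math. (2) 151 (2000), 93--124.

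\bibitem[T1]{T1} Taubes, C. H. {\it The Seiberg-Witten invariants and symplectic forms.} Math. Res. Lett. 1 (1994), 809--822.

\bibitem[T2]{T2} Taubes, C. H. {\it More constraints on symplectic forms from Seiberg-Witten invariants.} Math. Res. Lett. 2 (1995), 9--13.

\bibitem[T3]{T3} Taubes, C. H. {\it $\mathrm{SW}\Rightarrow\mathrm{Gr}$: from the Seiberg-Witten equations to pseudo-holomorphic curves.} J. Amer. Math. Soc. 9 (1996), 845--918.

\bibitem[U]{U} Usher, M. {\it Minimality and symplectic sums.} Int. Math. Res. Not. 2006, Art. ID 49857.

\bibitem[Z]{Z} Zhang, B. {\it Monopoles and foliations without holonomy-invariant transverse measure.} arXiv:1603.08136.

\end{thebibliography}
\end{document}
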